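\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[centering,text={15.5cm,23cm}]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\shO}{\mathcal{O}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\title[Hodge classes on Chow-trivial threefolds]
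{Congruences for curves via $p$-adic degenerations and failure of the integral
Hodge conjecture for threefolds with trivial Chow groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth projective threefolds whose Chow groups inject into
cohomology and for which the integral Hodge conjecture fails. This answers a
question of Diaz. Examples exist over $\QQ$ in each of the Kodaira dimensions
$0,1,2,3$, which are all the possible ones.

One example is simply connected and violates the conjecture even modulo torsion.
In another series of examples the Hodge numbers are constant, while the defect
of the conjecture surjects onto any prescribed finite abelian group.

The obstruction comes from the Berkovich space of the threefold at a prime of bad
reduction: classes in the second cohomology of this space vanish on all algebraic
curves.
\end{abstract}

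\maketitle
\tableofcontents

\section{Introduction}

An \emph{integral Hodge class} on a smooth complex projective variety $X$ is an
element of $H^{2i}(X,\ZZ)$ whose image in complex cohomology has type $(i,i)$.
The classes of algebraic cycles are of this kind. Denote by $Z^{2i}(X)$ the group
of integral Hodge classes modulo classes of cycles. The integral Hodge conjecture
for $X$ is the statement that these groups vanish. It is false in general, by the
examples of Atiyah and Hirzebruch \cite{AH62} and of Koll\'ar \cite{Ko92}. For a
threefold, only $Z^4(X)$ can be non-zero, and this group is finite. It is a basic
problem to decide which geometric conditions on a threefold force it to vanish.

Smallness of the Chow groups is a natural candidate. Following \cite{Di22}, call
$X$ \emph{Chow-trivial} if the total Chow group $\CH^*(X)$ has finite rank. From
the point of view of cycles with rational coefficients, such a variety looks like
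a toric variety. Diaz found Chow-trivial varieties with a non-algebraic torsion
class in $H^4(X,\ZZ)$ in every dimension at least four (\cite{Di22},
Theorem~1.1), and he left open whether a Chow-trivial threefold can violate the
integral Hodge conjecture. Since the conjecture holds for curves and surfaces,
this was the only dimension remaining.

In this paper we show that such threefolds exist, and that the failure can be
arbitrarily large. All examples are resolutions of quotients of products of three
curves, given by explicit equations.

\subsection{Classes of weight zero}
\label{Sub: weight zero}
Let $p$ be an odd prime and fix an isomorphism of fields $\CC_p\simeq\CC$. A
complex projective variety $X$ can then be viewed as a variety over $\CC_p$. We
write $X^\an$ for the associated Berkovich analytic space and $|X|$ for its
underlying topological space. If $X$ has a strictly semistable model, $|X|$ is
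homotopy equivalent to the dual complex of the special fiber. For $m$ prime to
$p$ there is a natural homomorphism of rings
\begin{equation}
\label{Eqn: epsilon}
\varepsilon:H^*(|X|,\ZZ/m)\lra H^*(X(\CC),\ZZ/m),
\end{equation}
recalled in \S\ref{Sub: Berkovich}. From now on, homology and cohomology groups
of a variety without vertical bars are those of its complex points.

\begin{definition}
A class in $H^*(X,\ZZ/m)$ has \emph{weight zero} if it lies in the image of
$\varepsilon$.
\end{definition}

The name refers to the analogous map with rational coefficients, whose image is
the weight zero part of cohomology \cite{Be00}. The Berkovich space of a curve is
one-dimensional, and this has the following consequence, proved in
\S\ref{Sub: curves}.

\begin{proposition}
\label{Prop: criterion}
If $\alpha\in H^2(X,\ZZ/m)$ has weight zero, then $\langle\alpha,[Z]\rangle=0$
for every algebraic one-cycle $Z$ on $X$.
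\end{proposition}

With rational coefficients such a statement would be empty for a Chow-trivial
variety, which has no weight zero cohomology in positive degree. With finite
coefficients it gives congruences for curves that need not hold for all classes
in $H_2(X,\ZZ)$.

\subsection{Statements of main results}
For a threefold we identify $H^4(X,\ZZ)$ with $H_2(X,\ZZ)$ by Poincar\'e duality.
Chow groups are always taken over $\CC$. All our examples are Chow-trivial in the
strong sense that the cycle class map
\begin{equation}
\label{Eqn: cycle map}
\CH^*(X)\lra H^*(X,\ZZ)
\end{equation}
is injective. They satisfy $H^2(X,\shO_X)=0$, so every element of $H^4(X,\ZZ)$ is
a Hodge class.

\begin{theorem}
\label{Thm: main}
For each $\kappa\in\{0,1,2,3\}$ there is a smooth projective threefold $X$ of
Kodaira dimension $\kappa$, defined over $\QQ$, such that
\eqref{Eqn: cycle map} is injective and $Z^4(X)\neq0$.
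\end{theorem}

The list of Kodaira dimensions is complete. A threefold of Kodaira dimension
$-\infty$ is uniruled, and then $Z^4(X)=0$ by a theorem of Voisin (\cite{Vo06},
Theorem~2). In Kodaira dimensions zero and one we prove more.

\begin{theorem}
\label{Thm: non-torsion}
There is a simply connected smooth projective threefold $X$ of Kodaira dimension
zero, defined over $\QQ$, with the following properties.
\begin{enumerate}
\item The map \eqref{Eqn: cycle map} is injective.
\item There is a divisor $D\subset X_\CC$, a disjoint union of eight planes, that
has even degree on every curve and odd degree on some class in $H_2(X,\ZZ)$.
\end{enumerate}
In particular, the integral Hodge conjecture for $X$ fails even modulo torsion.
\end{theorem}

\begin{theorem}
\label{Thm: unbounded}
Let $m\ge2$ and $r\ge1$. There is a smooth projective threefold $X$ of Kodaira
dimension one, defined over a number field, with the following properties.
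\begin{enumerate}
\item The map \eqref{Eqn: cycle map} is injective, and the Betti numbers of $X$
are $1,0,19,0,19,0,1$.
\item There is a homomorphism $H^4(X,\ZZ)\to(\ZZ/m)^r$ that vanishes on all
algebraic classes and is surjective on the torsion subgroup.
\end{enumerate}
For $m=2$ and $r=1$ one can take $X$ defined over $\QQ$.
\end{theorem}

Thus neither the exponent nor the number of generators of $Z^4(X)$ is bounded on
Chow-trivial threefolds with given Hodge numbers. These theorems are proved in
Section~\ref{Sect: examples}. They give lower bounds for $Z^4(X)$; we do not
determine this group exactly.

\subsection{Applications}

\subsubsection{Higher dimensions}
By the projective bundle formula, injectivity of \eqref{Eqn: cycle map} passes
from a threefold $X$ to $X\times\PP^{n-3}$, and
$Z^{2i}(X\times\PP^{n-3})\simeq Z^4(X)$ for $2\le i\le n-1$. We obtain the
following.

\begin{corollary}
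Let $n\ge3$ and $2\le i\le n-1$. Every finite abelian group is a quotient of
$Z^{2i}(X)$ for some Chow-trivial variety $X$ of dimension $n$. There is also a
simply connected Chow-trivial variety of dimension $n$ with an integral Hodge
class of degree $2i$ that is not algebraic modulo torsion.
\end{corollary}

\subsubsection{Unramified cohomology}
If $\CH_0(X)$ is supported on a surface, then $Z^4(X)$ is isomorphic to the
unramified cohomology group $H^3_{\mathrm{nr}}(X,\QQ/\ZZ)$, by a theorem of
Colliot-Th\'el\`ene and Voisin \cite{CTV12}. Hence
Theorem~\ref{Thm: unbounded} has the following consequence.

\begin{corollary}
Every finite abelian group embeds into $H^3_{\mathrm{nr}}(X,\QQ/\ZZ)$ for some
smooth projective threefold $X$ with $\CH_0(X)=\ZZ$, $b_2(X)=19$ and $b_3(X)=0$.
\end{corollary}

\subsection{Relation to other works}
Apart from \cite{Di22}, the closest results are those of Ottem and Suzuki
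\cite{OS20}, \cite{OS23}. They constructed pencils of Enriques surfaces with
$\CH_0(X)=\ZZ$ and $Z^4(X)\neq0$. As in Theorem~\ref{Thm: non-torsion}, their
obstruction is a congruence involving the intersection numbers of curves with
certain planes. Their threefolds have non-zero intermediate Jacobians, so
$\CH^2(X)$ has infinite rank.

The use of degenerations against the integral Hodge conjecture goes back to
Koll\'ar \cite{Ko92}. The idea of degenerating modulo $p$, in order to obtain
examples over number fields, is due to Hassett and Tschinkel, see \cite{To13}.
Benoist and Ottem \cite{BO20} showed that the conjecture fails for the product of
an Enriques surface with a very general curve of positive genus.
Colliot-Th\'el\`ene \cite{CT19} extended this to other products with elliptic
curves, using an argument of Gabber, and Alexandrou \cite{Al26} recently found a
product of a surface with an elliptic curve for which it fails modulo torsion.
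These varieties are irregular, hence not Chow-trivial.

The threefolds in \S\ref{Sub: kappa 1} and \S\ref{Sub: kappa 2,3} are resolved
quotients of products of a surface and a curve, and the non-algebraic classes on
these products are of the type found in \cite{BO20} and \cite{CT19}. What has to
be arranged is a group action that removes all transcendental cohomology while
retaining the obstruction. In the same way, the threefold in \S\ref{Sub: kappa 0}
is birational to a quotient of a Kummer threefold. Kummer varieties were
introduced as a source of counterexamples by Diaz \cite{Di20}, by way of
unramified cohomology. Our proofs do not rely on any of these earlier
counterexamples.

\section{From Berkovich spaces to congruences for curves}
\label{Sect: congruences}

Throughout, $p$ is an odd prime, $m$ is prime to $p$, and varieties are defined
over $\CC_p\simeq\CC$. We identify $\mu_m$ with $\ZZ/m$ by choosing a primitive
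$m$-th root of unity $\zeta$.

\subsection{Facts on Berkovich spaces}
\label{Sub: Berkovich}
We use the following results. The cohomology of $|X|$ is sheaf cohomology.

\begin{enumerate}
\item[(B1)] If $X$ is projective, then $|X|$ is a compact Hausdorff space of
covering dimension at most $\dim X$ (\cite{Be90}, \S\S3.2, 3.4). In particular,
$H^i(|X|,\ZZ/m)=0$ for $i>\dim X$.
\item[(B2)] If a finite group $G$ acts on a quasi-projective variety $X$, then
$|X|\to|X/G|$ is surjective and its fibers are the $G$-orbits (\cite{Be90},
\S1.3). For projective $X$ it follows by compactness that $|X/G|=|X|/G$ as
topological spaces.
\item[(B3)] A finite \'etale morphism of analytic spaces is a local isomorphism
at every point where it induces an isomorphism of completed residue fields
(\cite{Be93}, Theorem~3.4.1).
\item[(B4)] The \'etale cohomology groups of $X$ and of $X^\an$ with coefficients
in $\ZZ/m$ are canonically isomorphic (\cite{Be93}, \S7.5).
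\end{enumerate}

Open subsets of $|X|$ are \'etale over $X^\an$, so there is a morphism of sites
from the \'etale site of $X^\an$ to $|X|$. The map $\varepsilon$ in
\eqref{Eqn: epsilon} is the pull-back along this morphism, followed by (B4) and
the comparison of \'etale and singular cohomology. It is functorial in $X$ and
respects cup products. Thus pull-backs and cup products of classes of weight zero
have weight zero.

We say that an \'etale torsor under a finite group is \emph{locally split} over
an open set $U\subset|X|$ if it has analytic sections on the members of an open
covering of $U$. A $\ZZ/m$-torsor that is locally split over $|X|$ is given by a
\v Cech cocycle on $|X|$. Hence its class in $H^1(X,\ZZ/m)$ has weight zero.

\begin{lemma}
\label{Lem: split}
Let $X'\to X$ be an \'etale torsor under a finite group $G$, and let
$U\subset|X|$ be open. If $G$ acts freely on the preimage of $U$ in $|X'|$, then
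the torsor is locally split over $U$.
\end{lemma}

\begin{proof}
Each point of $U$ has as many preimages as the degree of the covering. So all
extensions of completed residue fields over $U$ are trivial, and (B3) applies.
\end{proof}

We also use the following elementary fact. Since $p\nmid m$, the binomial series
for $(1+u)^{1/m}$ has coefficients in $\ZZ_p$. Therefore
\begin{equation}
\label{Eqn: roots}
\text{if $u$ is analytic and $|u|<1$ on $U$, then $1+u$ is an $m$-th power on $U$.}
\end{equation}

\subsection{Proof of Proposition~\ref{Prop: criterion}}
\label{Sub: curves}
We may assume that $Z$ is an irreducible curve. Let $\nu:\tilde Z\to X$ be its
normalization. The class $\nu^*\alpha$ has weight zero, and
$H^2(|\tilde Z|,\ZZ/m)=0$ by (B1). Hence $\nu^*\alpha=0$ and
$\langle\alpha,[Z]\rangle=\langle\nu^*\alpha,[\tilde Z]\rangle=0$.
\qed

\subsection{Divisors of weight zero}
Cup products of locally split torsors are one source of weight zero classes in
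degree two. A second source is provided by parts of a branch divisor.

\begin{proposition}
\label{Prop: branch divisor}
Let $\varphi:X'\to X$ be a double cover of smooth projective varieties with
covering involution $\iota$, branched along a disjoint union of divisors
$D\sqcup D'$. Assume there is a continuous function $h:|X|\to[-1,1]$ such that
\begin{enumerate}
\item $h=1$ on $|D|$ and $h=-1$ on $|D'|$;
\item $\iota$ acts freely on the preimage in $|X'|$ of $\{-1<h<1\}$.
\end{enumerate}
Then the class of $D$ in $H^2(X,\ZZ/2)$ has weight zero. In particular, $D$ has
even degree on every curve in $X$.
\end{proposition}

\begin{proof}
Write $X'=\{t^2=s\}$ in the total space of a line bundle $L$, where $s$ is a
section of $L^{\otimes2}$ with zero divisor $D+D'$. The open sets $U=\{h>-1\}$
and $U'=\{h<1\}$ cover $|X|$. By the Kummer sequence, the class of $D$ in
$H^2(X^\an,\mu_2)$ is the class of the gerbe of square roots of $\shO(D)$.

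This gerbe has an object over each of the two open sets. The set $U$ does not
meet $D'$, so there is an isomorphism $\shO(D)|_U\simeq L^{\otimes2}|_U$ sending
the canonical section to $s$. Thus $L$ is a square root over $U$. The set $U'$
does not meet $D$, so the canonical section makes the trivial bundle a square
root over $U'$. It follows that the class of the gerbe is the image, under the
Mayer--Vietoris boundary map
\[
H^1_{\text{\'et}}(U\cap U',\mu_2)\lra H^2_{\text{\'et}}(X^\an,\mu_2),
\]
of the torsor of isomorphisms between the two square roots. Such an isomorphism
is a section $t$ of $L$ with $t^2=s$. So this torsor is the restriction of
$X'\to X$ to $U\cap U'$.

By (2) and Lemma~\ref{Lem: split}, the torsor is locally split. Its class
therefore comes from the cohomology of the topological space $U\cap U'$. The
Mayer--Vietoris sequences of $|X|$ and of the \'etale site of $X^\an$ are
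compatible with pull-back, so the class of $D$ comes from $H^2(|X|,\ZZ/2)$. The
last statement follows from Proposition~\ref{Prop: criterion}.
\end{proof}

\subsection{A Tate curve}
\label{Sub: Tate}
All examples involve the elliptic curve
\[
E:\quad w^2=u(u-1)(u-p)
\]
and its rational point $a=(0,0)$ of order two. This curve has multiplicative
reduction at $p$. By Tate's uniformization, $E^\an\simeq\GG_m^\an/q^\ZZ$ for some
$q\in\CC_p$ with $0<|q|<1$. If $T$ is the coordinate on $\GG_m$, then
$\log|T|/\log|q|$ descends to a continuous map
\[
\theta:|E|\lra\RR/\ZZ.
\]
For $x\in|E|$ and $c\in E(\CC_p)$ it satisfies
\begin{equation}
\label{Eqn: theta}
\theta(-x)=-\theta(x),\qquad\theta(x+c)=\theta(x)+\theta(c).
\end{equation}
The points of $E(\CC_p)$ with $\theta=0$ reduce to smooth points of the minimal
Weierstrass model (\cite{Si94}, Chapter~V). Since $a$ reduces to the node,
$\theta(a)=1/2$. More generally, an $m$-th root of $q$ defines a point $a_m$ of
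order $m$ with $\theta(a_m)=1/m$. We take $a_2=a$.

The isogeny $\GG_m^\an/q^{m\ZZ}\to\GG_m^\an/q^\ZZ$ is a connected, locally split
$\ZZ/m$-torsor. Its class
\begin{equation}
\label{Eqn: eta}
\eta\in H^1(E,\ZZ/m)
\end{equation}
thus has weight zero and is surjective as a homomorphism $H_1(E,\ZZ)\to\ZZ/m$.

\section{Chow-trivial quotients of threefolds}
\label{Sect: quotients}

\subsection{Resolution of isolated fixed points}
The last step in each of our examples is the following standard construction.

\begin{construction}
\label{Constr: X}
Let $W$ be a smooth projective threefold with an action of a finite group $Q$.
Assume that every non-trivial stabilizer has order two and acts by $-1$ on the
tangent space. There are then only finitely many points with non-trivial
stabilizer. Denote by $W^\circ$ their complement and by $b:\tilde W\to W$ their
blow-up, with exceptional divisor $R$. The non-trivial stabilizers on $\tilde W$
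act as reflections along $R$. Hence
\[
X=X(W,Q):=\tilde W/Q
\]
is a smooth projective threefold. Denote the quotient map by
$\varphi:\tilde W\to X$. The complement of $X^\circ=W^\circ/Q$ in $X$ is a
disjoint union of planes, one for each $Q$-orbit in $W\setminus W^\circ$. If $W$
and the action are defined over a subfield of $\CC$, then so is $X$.
\end{construction}

\begin{lemma}
\label{Lem: X}
In the situation of Construction~\ref{Constr: X}, let $N$ be the number of
$Q$-orbits in $W\setminus W^\circ$.
\begin{enumerate}
\item $X$ and $W$ have the same Kodaira dimension.
\item $b_i(X)=\dim H^i(W,\QQ)^Q+N$ for $i=2,4$, and $b_i(X)=\dim H^i(W,\QQ)^Q$
otherwise.
\item There is a homomorphism $\rho:H_2(X,\ZZ)\to H_2(W,\ZZ)$ mapping algebraic
classes to algebraic classes, with the following property. For each
$\gamma\in H_2(W,\ZZ)$ there exists $\bar\gamma\in H_2(X,\ZZ)$ with
\[
\rho(\bar\gamma)=\sum_{g\in Q}g_*\gamma,
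\]
and $\bar\gamma$ is a torsion class if this sum is a torsion class.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $K_{\tilde W}=b^*K_W+2R=\varphi^*K_X+R$. Thus $\varphi^*K_X=b^*K_W+R$.
Since $\varphi$ is finite and $R$ is effective and $b$-exceptional, this proves
(1). Statement (2) follows from $H^*(X,\QQ)=H^*(\tilde W,\QQ)^Q$.

For (3), let $\varphi^!:H_2(X,\ZZ)\to H_2(\tilde W,\ZZ)$ be Poincar\'e dual to
$\varphi^*$, and put $\rho=b_*\varphi^!$. Both maps preserve algebraic classes.
Removing finitely many points from a real six-manifold does not change $H_2$, so
we may view $\gamma$ as an element of $H_2(W^\circ,\ZZ)=H^4_c(W^\circ,\ZZ)$. Let
$\bar\gamma$ be its image in $H_2(X,\ZZ)$. Since $W^\circ\to X^\circ$ is an
unramified Galois covering, $\varphi^*\varphi_*=\sum_g g_*$ on
$H^4_c(W^\circ,\ZZ)$. Pull-back by the proper map $\varphi$ commutes with
extension by zero. Hence $\varphi^!\bar\gamma$ is the image of
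$\sum_g g_*\gamma\in H_2(W^\circ,\ZZ)$ in $H_2(\tilde W,\ZZ)$, which gives the
formula for $\rho(\bar\gamma)$. If the sum is torsion, then so is
$\varphi_*\varphi^!\bar\gamma=|Q|\cdot\bar\gamma$.
\end{proof}

\subsection{Chow groups}
We say that a group acts \emph{diagonally} on a product if the action is induced
by an action on each factor. The actions on the factors need not be faithful.

\begin{lemma}
\label{Lem: Chow}
Let a finite group $G$ act faithfully and diagonally on a product
$Y=C_1\times C_2\times C_3$ of smooth connected projective curves. Assume that
\begin{equation}
\label{Eqn: no invariants}
\Big(\bigotimes_{i\in I}H^1(C_i,\QQ)\Big)^G=0
\quad\text{for all non-empty } I\subset\{1,2,3\}.
\end{equation}
Let $X$ be a smooth projective threefold birational to $Y/G$ with $b_3(X)=0$.
Then $H^i(X,\shO_X)=0$ for $i>0$, and the cycle class map \eqref{Eqn: cycle map}
is injective.
\end{lemma}

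\begin{proof}
Let $J_i$ be the Jacobian of $C_i$ and put $M_i=J_i(\CC)\otimes\QQ$. As a
$\QQ[G]$-module, $\CH_0(C_i)_\QQ=\QQ\oplus M_i$. An element of $\ZZ[G]$ acting as
zero on $H_1(C_i,\ZZ)$ acts as zero on $J_i$. Hence $M_i$ is a direct sum of
irreducible representations occurring in $H_1(C_i,\QQ)\simeq H^1(C_i,\QQ)$. By
\eqref{Eqn: no invariants}, $\bigotimes_{i\in I}M_i$ has no invariants for
$I\neq\emptyset$. The exterior product
\[
\CH_0(C_1)_\QQ\otimes\CH_0(C_2)_\QQ\otimes\CH_0(C_3)_\QQ\lra\CH_0(Y)_\QQ
\]
is equivariant and surjective. It follows that $\CH_0(Y)_\QQ^G=\QQ$.

Resolve the rational map $Y\dashrightarrow X$ to a morphism $\psi:Y'\to X$ with
$Y'$ smooth and projective. Then $\CH_0(Y')=\CH_0(Y)$. The map
$\psi^*:\CH_0(X)_\QQ\to\CH_0(Y)_\QQ$ is injective because $\psi_*\psi^*$ is
multiplication by $|G|$. The group $\CH_0(X)$ is generated by the points of any
dense open subset, and $\psi^*$ maps a general point to the sum over a $G$-orbit.
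So the image of $\psi^*$ consists of invariants, and $\CH_0(X)_\QQ=\QQ$.

The zero-cycles of degree zero on $X$ thus form a torsion group. This group
surjects onto the Albanese variety, which is therefore trivial. By Roitman's
theorem \cite{Ro80}, the Albanese map is injective on torsion, so
$\CH_0(X)=\ZZ$.

For a smooth projective variety with $\CH_0(X)=\ZZ$, one has $H^i(X,\shO_X)=0$
for $i>0$, and the Abel--Jacobi map is an isomorphism from the group
$\CH^2(X)_{\mathrm{hom}}$ of homologically trivial cycles to the intermediate
Jacobian $J^3(X)$ (\cite{BS83}; see also \cite{Vo14}, Theorem~6.24). The first
statement gives $\Pic(X)=H^2(X,\ZZ)$. The second gives
$\CH^2(X)_{\mathrm{hom}}=0$, since $b_3(X)=0$.
\end{proof}

\section{Construction of the counterexamples}
\label{Sect: examples}

We keep the notation $E$, $a$, $a_m$, $\theta$, $\eta$ from \S\ref{Sub: Tate}.

\subsection{Kodaira dimension zero}
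\label{Sub: kappa 0}
Here $p$ is any odd prime.

\begin{construction}
\label{Constr: kappa 0}
Let $V\simeq(\ZZ/2)^2$ be the group of automorphisms of $E^3$ changing the signs
of an even number of coordinates. The involution
\[
\iota(x_1,x_2,x_3)=(a-x_1,\,a-x_2,\,a-x_3)
\]
commutes with $V$. Put $G=V\times\langle\iota\rangle$.

We resolve $E^3/V$ as in \cite{Bo97}, \cite{Vo93}. Let $K$ be the Kummer K3
surface of $E\times E$, and let $\sigma$ be the involution of $K$ induced by
$(x_1,x_2)\mapsto(-x_1,x_2)$. Since $\sigma$ acts by $-1$ on the holomorphic
two-form, its fixed locus is a disjoint union of smooth curves. These curves are
rational. Indeed, they lie in the union of the sixteen exceptional curves and the
strict transforms of the images of $\{e\}\times E$ and $E\times\{e\}$ for
$e\in E[2]$. Blow up the fixed locus of $(\sigma,-1)$ in $K\times E$, and let $W$
be the quotient by this involution. Then $W$ is a smooth projective threefold
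with trivial canonical bundle. There is a birational morphism $W\to E^3/V$, which
is an isomorphism over the image of the locus where $V$ acts freely. The centers
of all blow-ups are invariant under $\iota$, so $\iota$ lifts to $W$.

A point $x\in E^3$ maps to a fixed point of $\iota$ in $E^3/V$ if and only if
$\iota(x)=v(x)$ for some $v\in V$. If $v\neq1$, this requires $a-x_i=-x_i$ for
some $i$, which is impossible. So $v=1$ and $2x_i=a$ for all $i$. There are $64$
such points, and $V$ acts freely on them. Thus $\iota$ has exactly $16$ fixed
points on $W$, and it acts by $-1$ on the tangent spaces at these points. Define
\[
X=X(W,\langle\iota\rangle).
\]
This threefold is defined over $\QQ$ and contains $16$ distinguished planes.
\end{construction}

\begin{lemma}
\label{Lem: kappa 0}
The threefolds $W$ and $X$ of Construction~\ref{Constr: kappa 0} are simply
connected. Moreover, $X$ has Kodaira dimension zero and satisfies the hypotheses
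of Lemma~\ref{Lem: Chow}.
\end{lemma}

\begin{proof}
We use Armstrong's theorem \cite{Ar68}: if a group acts properly discontinuously
on a simply connected manifold and is generated by elements having a fixed point,
then the quotient is simply connected. The threefold $W$ is the quotient of a
blow-up of $K\times\CC$ by $H_1(E,\ZZ)\rtimes\ZZ/2$. This group is generated by
the maps $(y,z)\mapsto(\sigma(y),\lambda-z)$ with $\lambda\in H_1(E,\ZZ)$, all of
which have fixed points. So $W$ is simply connected. The same theorem applied to
the action of $\iota$ on $\tilde W$ shows that $X$ is simply connected. Its
Kodaira dimension is zero by Lemma~\ref{Lem: X}.

The group $G$ acts on the three copies of $H^1(E,\QQ)$ through a surjection
$G\to\{\pm1\}^3$. Hence \eqref{Eqn: no invariants} holds. It remains to compute
$b_3(X)$. The involution $\sigma$ preserves each exceptional curve of $K$, so its
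$(-1)$-eigenspace on $H^2(K,\QQ)$ is $H^1(E,\QQ)^{\otimes2}$. The curves blown up
in $K\times E$ are rational and do not contribute to $H^3$. Therefore
\[
H^3(W,\QQ)=\big(H^2(K,\QQ)\otimes H^1(E,\QQ)\big)^{(\sigma,-1)}
=H^1(E,\QQ)^{\otimes3}.
\]
On this space $\iota$ acts by $-1$. So $b_3(X)=0$ by Lemma~\ref{Lem: X}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm: non-torsion}]
Statement (1) follows from Lemmas~\ref{Lem: kappa 0} and \ref{Lem: Chow}. We
prove (2) in three steps.
\smallskip

\noindent\emph{Step I: Definition of $D$.}
Let $\theta_i:|E^3|\to\RR/\ZZ$ be the composition of the $i$-th projection with
$\theta$, and consider the continuous function
\[
h=\sin(2\pi\theta_1)\sin(2\pi\theta_2)\sin(2\pi\theta_3):\ |E^3|\lra[-1,1].
\]
By \eqref{Eqn: theta}, an element of $V$ changes the signs of an even number of
the $\theta_i$, while $\iota$ replaces $\theta_i$ by $\frac12-\theta_i$. Thus $h$
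is $G$-invariant. By (B2) it descends to a continuous function on $|E^3/G|$. We
pull it back along $X\to E^3/G$ and keep the notation $h$.

Of the four points $x\in E(\CC_p)$ with $2x=a$, two have $\theta(x)=\frac14$, and
their negatives have $\theta(x)=-\frac14$. Hence $h=1$ on eight of the $16$
planes in $X$, and $h=-1$ on the other eight. Let $D$ be the union of the former
and $D'$ the union of the latter.
\smallskip

\noindent\emph{Step II: $D$ has even degree on all curves.}
The double cover $\varphi:\tilde W\to X$ is branched along $D\sqcup D'$. A fixed
point of $\iota$ in $|\tilde W|$ maps to a fixed point in $|E^3/V|$. By (B2), the
latter is the image of a point $x\in|E^3|$ with $\iota(x)=v(x)$ for some
$v\in V$. Applying $\theta_i$ gives
\[
\tfrac12-\theta_i(x)=\pm\theta_i(x)\quad\text{in }\RR/\ZZ.
\]
The minus sign cannot occur. So $\theta_i(x)=\pm\frac14$ for all $i$, and
$h(x)=\pm1$. Thus $\iota$ acts freely over $\{-1<h<1\}$, and
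Proposition~\ref{Prop: branch divisor} applies.
\smallskip

\noindent\emph{Step III: $D$ is not divisible by two.}
Suppose the class of $D$ is divisible by two in $H^2(X,\ZZ)=\Pic(X)$. Then there
is a double cover of $X$ branched exactly along $D$. It restricts to a connected
\'etale double cover of $X^\circ$. Since $W$ is simply connected, so is
$W^\circ$, and hence $\pi_1(X^\circ)=\ZZ/2$. The restricted cover must then be
$W^\circ\to X^\circ$. But this cover has non-trivial monodromy around the
components of $D'$, a contradiction.

Since $X$ is simply connected, $H^2(X,\ZZ)=\Hom(H_2(X,\ZZ),\ZZ)$. Thus there is a
class $\gamma\in H_2(X,\ZZ)$ with $D\cdot\gamma$ odd. It is a Hodge class because
$H^2(X,\shO_X)=0$. By Step~II it is not the sum of an algebraic class and a
torsion class.
\end{proof}

\begin{remark}
The function $h$ factors through $(\RR/\ZZ)^3/G$. The quotient $(\RR/\ZZ)^3/V$ is
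a three-sphere, obtained by gluing two cubes along their boundaries, and $\iota$
acts on each cube by the reflection in its center. So $(\RR/\ZZ)^3/G$ is the
suspension of a real projective plane, with $D$ and $D'$ lying over the two cone
points. This space is rationally acyclic, but its second homology group is
$\ZZ/2$. This is the group responsible for the congruence in Step~II.
\end{remark}

\subsection{Kodaira dimension one}
\label{Sub: kappa 1}
Let $m\ge2$ and $r\ge1$, and choose an odd prime $p\nmid m$.

\begin{construction}
\label{Constr: kappa 1}
Choose algebraic numbers $c_1,\ldots,c_r\in\CC_p$ of absolute value one such that
the $4r$ numbers $\pm c_j^{\pm1}$ have pairwise distinct reductions. Put
\[
g_j(z)=\frac{z-c_j}{z-c_j-p},\qquad
f(z)=\prod_{j=1}^r\frac{g_j(z)\,g_j(-z)}{g_j(1/z)\,g_j(-1/z)}.
\]
Then $f(-z)=f(z)$ and $f(1/z)=1/f(z)$. The function $f$ has $8r$ zeros and poles.
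They are all simple, and none of them lies in $\{0,\infty,\pm1,\pm\sqrt{-1}\}$.
Let $C$ be the smooth projective curve with affine equation $y^m=f(z)$. It is
connected, and $2g(C)-2=-2m+8r(m-1)>0$.

Define automorphisms of $C\times E\times E$ by
\begin{align*}
\tau(z,y;\,x_1,x_2)&=(z,\zeta y;\ x_1+a_m,\ x_2),\\
\sigma_1(z,y;\,x_1,x_2)&=(1/z,1/y;\ -x_1,\ x_2+a),\\
\sigma_2(z,y;\,x_1,x_2)&=(-z,y;\ x_1+a,\ -x_2).
\end{align*}
The maps $\sigma_1,\sigma_2$ are commuting involutions with
$\sigma_1\tau\sigma_1=\tau^{-1}$ and $\sigma_2\tau\sigma_2=\tau$. The three maps
generate a group $G$ of order $4m$. The subgroup $\langle\tau\rangle$ acts
freely, so
\[
W=(C\times E\times E)/\langle\tau\rangle
\]
is smooth. It carries an action of $Q=\langle\sigma_1,\sigma_2\rangle$ and comes
with morphisms $z:W\to\PP^1$ and $x_2:W\to E$.

The group $Q$ acts freely on $\PP^1\setminus\{0,\infty,\pm1,\pm\sqrt{-1}\}$. Over
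each of the six remaining points, the fiber of $W$ is isomorphic to $E\times E$,
and the stabilizer of the point acts on this fiber as follows.
\begin{itemize}
\item Over $0$ and $\infty$ the stabilizer is generated by $\sigma_2$. It acts by
$(x_1,x_2)\mapsto(x_1+a,-x_2)$, hence freely.
\item Over $\pm1$ it is generated by $\sigma_1$, which translates $x_2$ by $a$
and hence acts freely.
\item Over $\pm\sqrt{-1}$ it is generated by $\sigma_1\sigma_2$, which acts by
$(x_1,x_2)\mapsto(c-x_1,a-x_2)$ for some $c\in E$. There are $16$ fixed points in
each of the two fibers, and the differential of $\sigma_1\sigma_2$ on $W$ at these
points is $-1$.
\end{itemize}
Thus Construction~\ref{Constr: X} applies, with $N=16$ orbits of fixed points.
Define $X=X(W,Q)$.
\end{construction}

The fibers of $W\to\PP^1$ over the zeros and poles of $f$ have multiplicity $m$.
Denote by $F_j$ the reduced fiber over $c_j$. Then $F_j=E'\times E$ with
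$E'=E/\langle a_m\rangle$.

If $g$ is a rational function on $W$ whose divisor is divisible by $m$, its
$m$-th roots form an \'etale $\mu_m$-torsor $P(g)$ over $W$. This applies to $f$
and to each $g_j$, viewed as functions on $W$. Since $y^m=f$ and
$\tau^*y=\zeta y$, the torsor $P(f)$ is $C\times E\times E\to W$. Let
$\xi_j\in H^1(W,\ZZ/m)$ be the class of $P(g_j)$.

\begin{lemma}
\label{Lem: xi}
The class $\xi_j$ has weight zero. Its restriction to $F_j$ is the class of the
covering $E\times E\to E'\times E$. Its restriction to the reduced fiber over any
point other than $c_j$ and $c_j+p$ is zero.
\end{lemma}

\begin{proof}
Cover $|\PP^1|$ by the two open discs
\[
U_j=\{|z-c_j|<1\},\qquad U_j'=\{|z-c_j|>|p|\}\cup\{\infty\}.
\]
On $U_j'$ the function $g_j=\big(1-p/(z-c_j)\big)^{-1}$ is an $m$-th power by
\eqref{Eqn: roots}. So $P(g_j)$ is trivial over the preimage of $U_j'$.

By the choice of the $c_i$, the rational function $f/g_j$ has neither zeros nor
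poles in $U_j$. It is therefore a constant times a product of factors
$(1+u)^{\pm1}$ with $|u|<1$ on $U_j$. By \eqref{Eqn: roots} it is the $m$-th
power of an invertible analytic function on $U_j$. Hence $P(g_j)\simeq P(f)$ over
the preimage of $U_j$. Now $\tau$ increases $\theta(x_1)$ by $1/m$, so
$\langle\tau\rangle$ acts freely on $|C\times E\times E|$. By
Lemma~\ref{Lem: split}, $P(f)$ is locally split. Thus $P(g_j)$ is locally split
over all of $|W|$, and $\xi_j$ has weight zero.

The second statement follows from the isomorphism $P(g_j)\simeq P(f)$, because
$c_j\in U_j$. The third holds because along any other fiber $g_j$ is regular with
a constant non-zero value.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm: unbounded}]
The threefold $X$ of Construction~\ref{Constr: kappa 1} is defined over a number
field. For $m=2$ and $r=1$ we may take $p=7$ and $c_1=2$. Then $\zeta=-1$ and
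$a_2=a$, so $X$ is defined over $\QQ$. Since $W$ has the \'etale cover
$C\times E\times E$, Lemma~\ref{Lem: X} shows that $X$ has Kodaira dimension one.

The automorphism $\tau$ acts trivially on the cohomology of $E\times E$, and it
has no invariants in $H^1(C,\QQ)$ because $C/\langle\tau\rangle=\PP^1$. The
involutions $\sigma_1$ and $\sigma_2$ act on the two copies of $H^1(E,\QQ)$ with
signs $(-1,1)$ and $(1,-1)$. Hence \eqref{Eqn: no invariants} holds, and
$H^*(W,\QQ)^Q$ has the Betti numbers of $(\PP^1)^3$. By Lemma~\ref{Lem: X}, the
Betti numbers of $X$ are $1,0,19,0,19,0,1$. Lemma~\ref{Lem: Chow} now proves (1).

For (2), consider the classes
\[
\alpha_j=\xi_j\cup x_2^*\eta\in H^2(W,\ZZ/m),\qquad j=1,\ldots,r.
\]
They have weight zero by Lemma~\ref{Lem: xi} and \eqref{Eqn: eta}. With $\rho$ as
in Lemma~\ref{Lem: X}, define
\[
\Phi:H_2(X,\ZZ)\lra(\ZZ/m)^r,\qquad
\Phi(\delta)=\big(\langle\alpha_j,\rho(\delta)\rangle\big)_{j=1,\ldots,r}.
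\]
By Proposition~\ref{Prop: criterion}, $\Phi$ vanishes on algebraic classes.

The covering $E\to E'$ is connected, so its class takes the value $1$ on some
$\lambda\in H_1(E',\ZZ)$. Choose also $\mu\in H_1(E,\ZZ)$ with
$\langle\eta,\mu\rangle=1$. Let $\gamma_i\in H_2(W,\ZZ)$ be the image of
$\lambda\times\mu\in H_2(F_i,\ZZ)$. By Lemma~\ref{Lem: xi},
$\langle\alpha_i,\gamma_i\rangle=\pm1$. For $g\in Q$ with $(g,i)\neq(1,j)$, the
fiber $g(F_i)$ lies over a point of $\PP^1$ whose reduction differs from that of
$c_j$. The same lemma then gives $\langle\alpha_j,g_*\gamma_i\rangle=0$. Hence the
classes $\bar\gamma_i$ provided by Lemma~\ref{Lem: X} satisfy
\[
\langle\alpha_j,\rho(\bar\gamma_i)\rangle
=\sum_{g\in Q}\langle\alpha_j,g_*\gamma_i\rangle=\pm\delta_{ij}.
\]
Thus $\Phi(\bar\gamma_1),\ldots,\Phi(\bar\gamma_r)$ generate $(\ZZ/m)^r$.

Finally, $H_2(W,\QQ)$ is the $\tau$-invariant part of
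$H_2(C\times E\times E,\QQ)$, and $\gamma_i$ lies in the K\"unneth component
$H_0(C)\otimes H_1(E)\otimes H_1(E)$. On this component $\sigma_1$ acts by $-1$.
So $\sum_g g_*\gamma_i$ is a torsion class, and by Lemma~\ref{Lem: X} so is
$\bar\gamma_i$.
\end{proof}

\subsection{Kodaira dimensions two and three}
\label{Sub: kappa 2,3}
We now take $m=3$ and $p\ge5$. The surface $S$ below belongs to one of the
families of surfaces with $p_g=q=0$ found by Bauer and Catanese \cite{BC04}.

\begin{construction}
\label{Constr: kappa 2,3}
Let $C$ be the smooth projective curve with affine equations
\[
y_1^3=\frac{z-1}{z+1},\qquad y_2^3=\frac{z-p}{z+p}.
\]
It is a connected cover of $\PP^1$ of degree nine and has genus four. The group
$H=\mu_3\times\mu_3$ acts on $C$ by rescaling $y_1$ and $y_2$. The involution
\[
\sigma(z,y_1,y_2)=(-z,1/y_1,1/y_2)
\]
normalizes $H$ and acts on it by inversion. Let $(s_1,s_2)\in H$ act on
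$C\times C$ by $(s_1,s_2)$ on the first factor and by $(s_1s_2,s_1/s_2)$ on the
second. This action is free, see Lemma~\ref{Lem: free} below. Hence
$S=(C\times C)/H$ is a smooth surface of general type. The diagonal action of
$\sigma$ descends to $S$.

Let $B$ be either $E$ or the curve of genus two
\[
w^2=(t^2-1)(t^2-2)(t^2-1-p).
\]
In the second case, $u=t^2-1$ defines a map $B\to E$ of degree two. In both cases
let $\sigma_B$ be the involution $w\mapsto-w$, which acts by $-1$ on
$H^1(B,\ZZ)$. Put
\[
W=S\times B,\qquad\iota=(\sigma,\sigma_B).
\]
Every lift of $\iota$ to $C\times C\times B$ acts on each factor by a non-trivial
involution. So $\iota$ acts by $-1$ on the tangent space at each of its fixed
points. Define $X=X(W,\langle\iota\rangle)$. The curves, the involutions and the
action of the group scheme $H$ are defined over $\QQ$, and hence so is $X$.
\end{construction}

\begin{lemma}
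\label{Lem: free}
The group $H$ acts freely on $|C\times C|$.
\end{lemma}

\begin{proof}
The discs $\{|z|<1\}$ and $\{|z|>|p|\}\cup\{\infty\}$ cover $|\PP^1|$. By
\eqref{Eqn: roots}, $(z-1)/(z+1)$ is the cube of an invertible function on the
first, and $(z-p)/(z+p)$ is the cube of an invertible function on the second.
Therefore, if $(s_1,s_2)$ fixes a point of $|C|$ over the first disc then
$s_1=1$, and if it fixes a point over the second disc then $s_2=1$.

An element fixing a point of $|C\times C|$ fixes both projections of this point.
So one of $s_1,s_2$ equals $1$, and one of $s_1s_2,s_1/s_2$ equals $1$. This
forces $s_1=s_2=1$.
\end{proof}

\begin{proposition}
\label{Prop: kappa 2,3}
The threefold $X$ of Construction~\ref{Constr: kappa 2,3} has Kodaira dimension
two if $B=E$, and three otherwise. The map \eqref{Eqn: cycle map} is injective,
and $H^4(X,\ZZ)$ contains a non-algebraic torsion class.
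\end{proposition}

\begin{proof}
The first statement follows from Lemma~\ref{Lem: X}, since $W$ has the \'etale
cover $C\times C\times B$.

Next we verify \eqref{Eqn: no invariants} for the action of
$G=H\rtimes\langle\iota\rangle$ on $C\times C\times B$. The quotients of $C$ by
$1\times\mu_3$ and by $\mu_3\times1$ are rational curves, with coordinates $y_1$
and $y_2$. So the characters of $H$ occurring in $H^1(C,\CC)$ for the first
factor are of the form $s_1^is_2^j$ with $i,j\in\{\pm1\}$. For the second factor
they are of the form $s_1^{i+j}s_2^{i-j}$ with $i,j\in\{\pm1\}$, and here exactly
one of the two exponents vanishes modulo three. None of these characters is
trivial, and neither is the product of a character from the first list with one
from the second. This proves \eqref{Eqn: no invariants} when $I$ meets $\{1,2\}$.
For $I=\{3\}$ it holds because $\sigma_B$ acts by $-1$. In particular,
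$H^1(S,\QQ)=0$, and $b_3(X)=0$ by Lemma~\ref{Lem: X}. Thus
\eqref{Eqn: cycle map} is injective by Lemma~\ref{Lem: Chow}.

A non-trivial character of $H$ defines a non-zero class $\xi\in H^1(S,\ZZ/3)$
with $\sigma^*\xi=-\xi$. It has weight zero by Lemmas~\ref{Lem: free} and
\ref{Lem: split}. Let $\eta_B\in H^1(B,\ZZ/3)$ be the pull-back of $\eta$. This
class also has weight zero, and it is non-zero because the degree of $B\to E$ is
prime to three. The exterior product
\[
\alpha=\xi\times\eta_B\in H^2(W,\ZZ/3)
\]
then has weight zero and satisfies $\iota^*\alpha=\alpha$.

Choose $\lambda\in H_1(S,\ZZ)$ and $\mu\in H_1(B,\ZZ)$ with
$\langle\xi,\lambda\rangle=\langle\eta_B,\mu\rangle=1$, and put
$\gamma=\lambda\times\mu$. Since $H_1(S,\ZZ)$ is finite, $\gamma$ is a torsion
class. Lemma~\ref{Lem: X} yields a torsion class $\bar\gamma\in H_2(X,\ZZ)$ with
\[
\langle\alpha,\rho(\bar\gamma)\rangle
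=\langle\alpha,\gamma+\iota_*\gamma\rangle=\pm2\neq0\quad\text{in }\ZZ/3.
\]
By Proposition~\ref{Prop: criterion}, $\rho(\bar\gamma)$ is not algebraic. Hence
$\bar\gamma$ is not algebraic either.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm: main}}
For $\kappa=0$ take the threefold of Theorem~\ref{Thm: non-torsion}. For
$\kappa=1$ take the threefold of Theorem~\ref{Thm: unbounded} with $m=2$ and
$r=1$. For $\kappa=2$ and $\kappa=3$ take the two threefolds of
Proposition~\ref{Prop: kappa 2,3}. All four are defined over $\QQ$, so the
resulting complex varieties do not depend on the isomorphism $\CC_p\simeq\CC$
chosen in \S\ref{Sub: weight zero}.
\qed

\end{document}
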